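\documentclass[12pt,a4paper,twoside]{amsart}

\usepackage[english]{babel}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage[DIV=14,BCOR=2cm]{typearea}
\usepackage{hyperref}

\allowdisplaybreaks

\newcommand{\IR}{\mathbb{R}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IC}{\mathbb{C}}
\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\IH}{\mathbb{H}}
\newcommand{\IA}{\mathbb{A}}
\newcommand{\IE}{\mathbb{E}}
\newcommand{\frakv}{\mathfrak{v}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calW}{\mathcal{W}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\Mp}{\operatorname{Mp}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\diag}{\operatorname{diag}}
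\newcommand{\adj}{\operatorname{adj}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\bs}{\backslash}
\newcommand{\dd}{\,\mathrm{d}}

\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{exmpl}[defn]{Example}
\newtheorem{rem}[defn]{Remark}

\theoremstyle{plain}
\newtheorem{thm}[defn]{Theorem}
\newtheorem{lem}[defn]{Lemma}
\newtheorem{cor}[defn]{Corollary}

\begin{document}

\title{A Gap in the Weights of Orthogonal Modular Forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a non-zero holomorphic modular form of half-integral weight for $O(2,l)$ has weight at least $(3l-14)/4$, for every arithmetic group and every multiplier system. In contrast, integral weights begin at the singular weight $l/2-1$. The proof compares two pseudo-Eisenstein series on the metaplectic cover of $\Spin(4,l+2)$ and averages the resulting inequality over a family of elliptic newforms.
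\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $L$ be an even lattice of signature $(2,l)$ with $l \geq 3$, put $V = L \otimes \IQ$ and write $\IH_l$ for the associated tube domain. We ask which weights a non-constant holomorphic modular form on $\IH_l$ can have, if all arithmetic subgroups of $O^+(V)$ and all multiplier systems are allowed. Two restrictions are known. A rational weight lies in $\frac12 \IZ$, as Hill \cite{Hill} showed following an idea of Deligne \cite{Deligne}. Moreover, the weight is at least the \emph{singular weight} $\frac l2 - 1$, see \cite{Bundschuh}, and \cite{Ma} for vector-valued forms. The second restriction is of a local nature. It is the condition for a lowest weight module of the real group to be unitary, and every larger weight satisfies it.

For integral weights this bound is the truth, since the additive Borcherds lift \cite[Theorem 14.3]{Borcherds} sends weight $k$ to the integral weight $\frac l2 - 1 + k$, and $k = 0$ and $k = \frac12$ are allowed. Low integral weights can also be reached with Eisenstein series. Kiefer expressed the Eisenstein series at the $0$-dimensional cusps as theta lifts \cite{Kiefer1} and obtained forms of singular weight as residues \cite{Kiefer2}. M\"uller and Scheithauer \cite{MuellerScheithauer} determined for unimodular lattices which Eisenstein series at the $1$-dimensional cusps are holomorphic in low weight. Much less is known about \emph{half-integral} weights, by which we always mean weights in $\frac12 + \IZ$. Wang and Williams \cite{WangWilliams} showed that holomorphic Borcherds products of half-integral weight exist for every $l$. We are not aware of a published lower bound beyond the singular weight. It turns out that half-integral weights begin much later than integral ones.

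\begin{thm}[{see Theorems \ref{thm:Cusp} and \ref{thm:All}}]\label{thm:Intro}
Let $F \neq 0$ be a holomorphic modular form of half-integral weight $\kappa$ on $\IH_l$. Then
$$\kappa \geq \frac{3l - 14}{4}.$$
If $F$ is a cusp form and $l \geq 10$, then $\kappa \geq \frac{3l-7}{4}$.
\end{thm}

So about $l/4$ consecutive half-integral weights do not occur at any level, although the corresponding representations of the real group are unitary. Every half-integral weight above $l$ does occur (Remark \ref{rem:Existence}). Hence the first half-integral weight is determined up to a factor $\frac43 + o(1)$. We do not claim that the constant $\frac34$ is optimal. The theorem also has a consequence for integral weights.

\begin{cor}[{see Corollary \ref{cor:Square}}]
A non-zero modular form of odd weight less than $\frac{3l-14}{2}$ vanishes to odd order along some divisor of $\IH_l$.
\end{cor}

We describe the proof. A cusp form of half-integral weight $\kappa$ gives a cuspidal representation $\pi$ of the metaplectic double cover of $\Spin(V)$. Let $g$ be an elliptic newform of weight $2\kappa - 1$ and level $Q = 3^j$, with primitive even character $\omega$ and normalized Hecke eigenvalues $\lambda_g(a)$. The Shimura--Waldspurger correspondence attaches to $g$ a representation of $\Mp_2$. We induce its product with $\pi$ to the cover of $\Spin(4,l+2)$. The unramified part of the intertwining operator is then a Dirichlet series
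$$\sum_{a,b \geq 1} \beta(a,b) \lambda_g(a) \omega(b) (ab^2)^{-2s},$$
where $\beta$ does not depend on $g$ and $\beta(1,1) = 1$. The Cauchy--Schwarz inequality for two pseudo-Eisenstein series gives

\begin{thm}[{see Theorem \ref{thm:KeyEstimate}}]
There is a function $\calW$ which vanishes on $(0,1)$ and satisfies $\lvert \calW(X) \rvert \asymp X^{l-1-\kappa}$ for large $X$, such that uniformly in $g$, $Q$ and $X$
$$\sum_{a,b \geq 1} \beta(a,b) \lambda_g(a) \omega(b)\, \calW\!\left(\frac{X}{ab^2}\right) \ll Q^{\frac{l+3}{2}}.$$
\end{thm}

A weighted average over $g$ isolates the size of the term $a = b = 1$ for $X$ almost as large as $Q^2$. This forces $2(l-1-\kappa) \leq \frac{l+3}{2}$. The gain over the singular weight comes from the exponent $-2s$. On the linear group the exponent is $-s$, and $\calW$ only grows like $X^{(l-1-\kappa)/2}$.

The strategy is modelled on that of Luo, Rudnick and Sarnak \cite{LRS}. They note that a non-tempered archimedean component forces a trivial zero on a whole family of twisted $L$-functions, and exclude this by averaging. Here the Dirichlet series is the Langlands--Shahidi quotient of Gao \cite{Gao}, and the growth of $\calW$ reflects a pole of the real intertwining operator at $s = \frac{l-1-\kappa}{2}$. The same point is central in \cite{MuellerScheithauer}. Removing the poles of Eisenstein series by a highly ramified twist is an idea from \cite{KimShahidi}. We need no analytic continuation of $L$-functions and no endoscopic classification.

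\section{Modular Forms of Half-Integral Weight}

Write $(\cdot,\cdot)$ for the bilinear form on $V$ and $q(x) = \frac12 (x,x)$. Let $\tilde{\calK}^+$ be one of the two components of
$$\{Z \in V \otimes \IC \mid (Z,Z) = 0,\ (Z,\overline{Z}) > 0\}.$$
The choice of an isotropic vector $z \in V$ identifies $\tilde{\calK}^+ / \IC^\times$ with the tube domain $\IH_l$ and gives a factor of automorphy $j(\sigma, Z)$, see \cite[Section 7]{Kiefer1}.

\begin{defn}
A holomorphic function $F : \IH_l \to \IC$ is a \emph{modular form} of weight $\kappa \in \frac12 \IZ$ if there is an arithmetic group $\Gamma \subseteq O^+(V)$ such that $F(\sigma Z)$ is a constant multiple of $j(\sigma,Z)^\kappa F(Z)$ for each $\sigma \in \Gamma$.
\end{defn}

Since $\Gamma$ has finite abelianization, the constants are roots of unity of bounded order. By the Koecher principle the Fourier expansion of $F$ at each $0$-dimensional cusp is supported on vectors $\lambda$ with $q(\lambda) \geq 0$. We call $F$ a \emph{cusp form} if only vectors with $q(\lambda) > 0$ occur. We also regard $F$ as a function on the double cover of $\tilde{\calK}^+$ which is homogeneous of degree $-\kappa$.

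The next lemma reduces our problem to cusp forms. It uses the first of the higher pullbacks of \cite{Williams}.

\begin{lem}\label{lem:Derivative}
Let $l \geq 4$ and let $F \neq 0$ be a modular form of weight $\kappa \neq 0$ for $V$. Then there is a non-zero cusp form of weight $\kappa + 1$ for a subspace of $V$ of signature $(2,l-1)$.
\end{lem}

\begin{proof}
Let $x \in V$ with $q(x) < 0$. At a point $Z \in \tilde{\calK}^+$ orthogonal to $x$, the vector $x$ is tangent to $\tilde{\calK}^+$. Put $F_x(Z) := \mathrm{d}F_Z(x)$. This function is holomorphic, homogeneous of degree $-\kappa-1$, and modular for the stabilizer of $x$. If $F = \sum_\lambda a(\lambda) e^{2\pi i(\lambda,Z)}$ at a cusp in $x^\perp$, then
$$F_x = 2\pi i \sum_\lambda (\lambda,x)\, a(\lambda) e^{2\pi i (\lambda,Z)}.$$
When $(\lambda,x) \neq 0$, the projection of $\lambda$ to $x^\perp$ has norm greater than $q(\lambda) \geq 0$. So $F_x$ is a cusp form.

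Suppose that all $F_x$ vanish. By density they also vanish for real $x$, so $\mathrm{d}F_Z$ is zero on the complex space $\langle Z, \overline{Z} \rangle^\perp$ for every $Z$. The differential of $(Z,\overline{Z})$ is zero there too, and this space maps onto the tangent space of $\IH_l$. Hence $\lvert F(Z) \rvert^2 q(\Im Z)^\kappa$ is constant on $\IH_l$. This is impossible, because $\log q(\Im Z)$ is not pluriharmonic.
\end{proof}

The spin group of a rational quadratic space of Witt index at least $2$ has a \emph{metaplectic double cover} over the adeles $\IA$. It comes from the extension of \cite{BrylinskiDeligne} whose quadratic form is $1$ on the coroots of long roots. We denote preimages in the cover by a tilde and use the following standard properties.
\begin{enumerate}
\item[(i)] The cover splits uniquely over the rational points and over unipotent subgroups. It splits over the $\IZ_p$-points for almost all $p$. For odd $p$ it splits uniquely over every pro-$p$ subgroup.
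\item[(ii)] The covers are compatible with inclusions of quadratic spaces. For the sum of two hyperbolic planes the spin group is $\SL_2 \times \SL_2$, and on each factor the cover is $\Mp_2$.
\item[(iii)] Commuting perfect subgroups have commuting preimages.
\end{enumerate}
A representation of a cover is \emph{genuine} if the kernel $\{\pm1\}$ of the covering map acts non-trivially.

Let $l \geq 5$, so that $V$ has Witt index $2$, and put $G = \Spin(V)$. The group $G(\IR)$ has fundamental group $\IZ$, and $\tilde{G}(\IR)$ is non-split by (ii). Hence $\tilde G(\IR)$ is the group of pairs consisting of $\sigma \in G(\IR)$ and a square root of $j(\sigma,\cdot)$.

\begin{lem}\label{lem:Adelic}
Suppose that there is a non-zero cusp form of half-integral weight $\kappa$. Then there is a genuine irreducible cuspidal representation $\pi$ of $\tilde{G}(\IA)$, a point $Z \in \tilde{\calK}^+$ and a unit vector $\frakv_\pi \in \pi_\infty$ such that
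\begin{equation}\label{eq:CoefficientPi}
\langle \pi_\infty(\sigma) \frakv_\pi, \frakv_\pi \rangle^2 = \left( \frac{(\sigma Z, \overline{Z})}{(Z,\overline{Z})} \right)^{-2\kappa} \qquad (\sigma \in \tilde{G}(\IR)).
\end{equation}
\end{lem}

\begin{proof}
Let $F$ be the cusp form. Choose a small compact open subgroup $K_f \subseteq G(\IA_f)$ and a splitting over it. Comparing this with the rational splitting lifts $\Gamma_1 = G(\IQ) \cap K_f$ to $\tilde{G}(\IR)$. Under this lift $F$ transforms by a character of $\Gamma_1$ of finite order. Its kernel is a congruence subgroup by Kneser's theorem \cite{Kneser}, so after shrinking $K_f$ the character is trivial.

By strong approximation $\sigma \mapsto F(\sigma Z)$ extends to a genuine cusp form on $G(\IQ) \bs \tilde{G}(\IA)$. Let $\pi$ be an irreducible constituent of the representation that it generates. Then $\pi_\infty$ is the unitary lowest weight module of scalar weight $\kappa$. The matrix coefficient of its lowest vector is a holomorphic function of $\sigma Z$, homogeneous of degree $-\kappa$ and invariant under the stabilizer of $Z$. This gives \eqref{eq:CoefficientPi}.
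\end{proof}

\section{Pseudo-Eisenstein Series on the Metaplectic Cover}

Until the end of Section \ref{sec:Averaging} we assume $l \geq 10$, fix $\kappa$ and $\pi$ as in Lemma \ref{lem:Adelic}, and put
$$k = 2\kappa - 1, \qquad \rho = \frac{l+3}{2}, \qquad \nu = l - 1 - \kappa.$$
As $\kappa \geq \frac l2 - 1$, the integer $k$ is even and at least $8$.

Let $W = E \oplus V \oplus E'$, where $E = \langle e_1, e_2 \rangle$ and $E' = \langle e_1', e_2' \rangle$ are isotropic, orthogonal to $V$, and $(e_i, e_j') = \delta_{ij}$. Put $H = \Spin(W)$. Let $P = MU$ be the stabilizer of $E$, where $M$ also stabilizes $E'$, and let $\overline{U}$ be the opposite unipotent radical. Write $A(m) \in \GL_2$ for the matrix of $m \in M$ on $E$. The modulus character of $P$ is $\lvert \det A \rvert^{2\rho}$. Fix $w \in H(\IQ)$ which interchanges $e_i$ and $e_i'$ and acts trivially on $V$.

The first factor of $\Spin(E \oplus E') = \SL_2 \times \SL_2$ lies in $M$ and acts on $E$ in the standard way. The second is generated by the centres of $U$ and $\overline{U}$. Its diagonal torus $D \cong \GL_1$ acts on $E$ by scalars. Multiplication gives an isogeny
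$$\SL_2 \times D \times G \to M$$
whose kernel is generated by $\iota = (-1,-1,-1)$. On points over $\IQ$ or $\IQ_v$ its image is the subgroup $M^1$ on which $\det A$ is a square. Since $V$ is isotropic, $\det A$ identifies $M^1 \bs M$ with the group of square classes. By (iii) the isogeny lifts to a homomorphism of the covers. An element $m \in M$ acts on the second $\SL_2$ like $\diag(\det A(m), 1)$. Therefore
\begin{equation}\label{eq:Hilbert}
m \tilde{x} m^{-1} = (\det A(m), x)_v\, \tilde{x} \qquad (\tilde{x} \in \tilde{D}(\IQ_v)),
\end{equation}
where $(\cdot,\cdot)_v$ is the Hilbert symbol. The group $\tilde{D}$ is abelian. We write $\gamma$ for its genuine automorphic character given by the Weil index of the standard additive character.

Let $Q = 3^j$ with $j \geq 2$, let $\omega$ be a primitive even character modulo $Q$, and let
$$g = \sum_{a \geq 1} \lambda_g(a) a^{\frac{k-1}{2}} e^{2\pi i a z} \in S_k(\Gamma_0(Q), \omega)$$
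be a normalized newform. Implied constants will never depend on $Q$ or $g$. For $p \neq 3$ write $\lambda_g(p) = \alpha_p + \alpha_p'$ with $\alpha_p \alpha_p' = \omega(p)$. The even characters modulo $Q$ form a group of odd order, so $\omega = \eta^2$ for a unique even $\eta$. We regard Dirichlet characters as Hecke characters, with $\eta_p(p) = \eta(p)$ for $p \neq 3$. Note that $\eta_v(-1) = 1$ for all $v$.

Twisting the automorphic representation of $g$ by $\eta^{-1}$ gives a cuspidal representation of $\PGL_2(\IA)$. At each prime $p$ it is induced from $(\chi_p, \chi_p^{-1})$, where $\chi_p$ is unitary. For $p \neq 3$ the character $\chi_p$ is unramified with $\chi_p(p) = \alpha_p / \eta(p)$, and $\chi_3 = \eta_3^{-1}$ on $\IZ_3^\times$.

We now apply Waldspurger's multiplicity formula, see \cite{Waldspurger} or the case $n=1$ of \cite{GanIchino}. The local packets at the primes have one element and the packet at $\infty$ has two. Exactly one of the two tensor products is automorphic. Hence there is a genuine cuspidal representation $\tau$ of $\Mp_2(\IA)$ such that
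$$\tau_p = \Ind(\gamma_p \chi_p) \quad \text{for all primes } p,$$
and $\tau_\infty$ is the holomorphic or the antiholomorphic discrete series of weight $\kappa$. As $\chi_p(-1) = 1$, the central characters of the $\tau_p$ do not depend on $g$. By automorphy neither does that of $\tau_\infty$. The two discrete series have different central characters, so $\tau_\infty$ is independent of $g$.

\begin{lem}\label{lem:Sigma}
There is a Dirichlet character $\psi$ with $\psi^2 = 1$, independent of $g$, such that the representations
$$\Sigma_v := \Ind_{\tilde{M}^1(\IQ_v)}^{\tilde{M}(\IQ_v)} (\tau_v \otimes \gamma_v \psi_v \eta_v \otimes \pi_v)$$
are defined and are the components of an irreducible cuspidal representation $\Sigma$ of $\tilde{M}(\IA)$. The component $\Sigma_\infty$ does not depend on $g$. The representations $\Sigma$ and $\Sigma^w := \Sigma(w \cdot w^{-1})$ have different central characters on a compact subgroup.
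\end{lem}

\begin{proof}
The kernel of $\Mp_2 \times \tilde{D} \times \tilde{G} \to \tilde{M}$ at $v$ is generated by the triples of signs with product $1$ and by a lift of $\iota$. The former act trivially on $\tau_v \otimes \gamma_v \eta_v \otimes \pi_v$. The latter acts by a sign $\epsilon_v$ which is independent of $g$ and is $1$ for almost all $v$. Since $\iota$ is rational, $\prod_v \epsilon_v = 1$. Choose $\psi$ with $\psi^2=1$ and $\psi_p(-1) = \epsilon_p$ for all primes $p$. Then also $\psi_\infty(-1) = \epsilon_\infty$, so the inducing representations descend to $\tilde{M}^1(\IQ_v)$. By \eqref{eq:Hilbert} their conjugates under $M^1 \bs M$ have distinct characters on $\tilde{D}$. Thus $\Sigma_v$ is irreducible.

A vector in $\bigotimes_v \Sigma_v$ gives a function on $\tilde{M}(\IA)$ which is left invariant under $M^1(\IQ)$. Its sum over $M^1(\IQ) \bs M(\IQ) = \IQ^\times / \IQ^{\times 2}$ is locally finite and is a cusp form. By \eqref{eq:Hilbert} the summands transform under distinct characters of $\tilde{D}(\IA)$, so the sum is not zero. This realizes $\Sigma$ in the cuspidal spectrum.

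Finally, the subgroup $1 + 3\IZ_3$ of $D(\IQ_3)$ lifts uniquely, and its lift is central by \eqref{eq:Hilbert}. It acts on $\Sigma$ by $\eta_3$ and on $\Sigma^w$ by $\eta_3^{-1}$. These differ, since $\eta_3$ has odd order greater than $1$ on this subgroup.
\end{proof}

Let $I(\Sigma,s)$ be the space of $\Sigma$-valued functions on $\tilde{H}(\IA)$ with
$$f(umh) = \lvert \det A(m) \rvert^{s+\rho}\, \Sigma(m) f(h) \qquad (u \in U(\IA),\ m \in \tilde M(\IA)).$$
Fix a large real number $s_1$. For $\Re(s) \geq s_1$ the integral
$$\calM(s) f(h) := \int_{U(\IA)} f(wuh) \dd u$$
defines a bounded operator $I(\Sigma,s) \to I(\Sigma^w,-s)$. Integration over $P \bs H$ gives a hermitian pairing of $I(\Sigma^w,-s)$ with $I(\Sigma^w, \overline{s})$, and a norm for $\Re(s) = 0$.

\begin{lem}\label{lem:CauchySchwarz}
For Paley--Wiener sections $f_s \in I(\Sigma,s)$ and $f_s' \in I(\Sigma^w,s)$ we have
$$\bigg\lvert \int_{\Re(s) = s_1} \langle \calM(s) f_s, f'_{\overline{s}} \rangle \dd s \bigg\rvert^2 \leq \int_\IR \lVert f_{it} \rVert^2 \dd t \int_\IR \lVert f'_{it} \rVert^2 \dd t.$$
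\end{lem}

\begin{proof}
Let $\calE_f$ and $\calE_{f'}$ be the pseudo-Eisenstein series of the two sections. The inner product formula \cite[II.2.1]{MoeglinWaldspurger}, which is proved there for covering groups, reads
$$\langle \calE_f, \calE_{f'} \rangle = \frac{1}{2\pi i} \int_{\Re(s) = s_1} \Big( \langle f_s, f'_{-\overline{s}} \rangle + \langle \calM(s) f_s, f'_{\overline{s}} \rangle \Big) \dd s,$$
where the values of the sections are paired as cusp forms on $\tilde{M}(\IA)$. By Lemma \ref{lem:Sigma} the spaces $\Sigma$ and $\Sigma^w$ are orthogonal. So the first term vanishes. In the same formula for $\langle \calE_f, \calE_f \rangle$ and $\langle \calE_{f'}, \calE_{f'} \rangle$ the second term vanishes, and we can move the contour to $\Re(s) = 0$. The claim is now the Cauchy--Schwarz inequality. This treats sections that are finite under a maximal compact subgroup. The general case follows by projecting to finitely many types and passing to the limit.
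\end{proof}

\section{Local Intertwining Integrals}

Let $S_0$ be a finite set of places which contains $\infty$, $2$, $3$ and all primes at which $V$, the cover, $w$, $\pi$ or $\psi$ is ramified. It does not depend on $g$. For $p \notin S_0$ the operator $\calM_p(s)$ maps the spherical section to a multiple $c_p(s)$ of the spherical section.

\begin{lem}\label{lem:Unramified}
For $p \notin S_0$ there is a symmetric power series $\Phi_p$ with constant term $1$, independent of $g$, such that $c_p(s) = \Phi_p(\alpha_p p^{-2s}, \alpha_p' p^{-2s})$.
\end{lem}

\begin{proof}
Choose a maximal split torus of $M$ over $\IQ_p$ with the usual coordinates $\varepsilon_1, \varepsilon_2, \ldots$, where $\varepsilon_1$ and $\varepsilon_2$ belong to $e_1$ and $e_2$. Embed $\tau_p$ and $\pi_p$ in unramified principal series. This embeds $I(\Sigma_p,s)$ in a principal series of $\tilde{H}(\IQ_p)$. The Gindikin--Karpelevich formula for covers \cite{Gao} states
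$$c_p(s) = \prod_r \frac{1 - q_r^{-1} t_r}{1 - t_r}.$$
Here $r$ runs over the roots in $U$, and $q_r$ is the size of the residue field of the $\SL_2$ attached to $r$. Put $n_r = 1$ if the cover splits over this $\SL_2$ and $n_r = 2$ otherwise. Then $t_r$ is the value of the inducing central character at a fixed lift of $r^\vee(p^{n_r})$. The formula is proved by factoring into rank one operators. If $H$ is not split over $\IQ_p$, the only additional rank one group is $\SL_2$ over the unramified quadratic extension, so the same proof applies.

The long roots in $U$ are $\varepsilon_1 + \varepsilon_2$ and $\varepsilon_i \pm \varepsilon_n$ with $i \leq 2 < n$, and they have $n_r = 2$. The short roots, if there are any, are $\varepsilon_1, \varepsilon_2$, with coroots $2\varepsilon_1, 2\varepsilon_2$. So in all cases
$$n_r r^\vee = 2a_1 \varepsilon_1 + 2a_2 \varepsilon_2 + y$$
with integers $a_1, a_2 \geq 0$, not both zero, and a cocharacter $y$ of $G$ with even coordinates. The element $(2\varepsilon_1)(p)$ is the product of $\diag(p,p^{-1}) \in \SL_2$ and $p \in D$. Up to a root of unity independent of $g$, the inducing character takes on it the value $\chi_p(p) \eta(p) p^{-2s} = \alpha_p p^{-2s}$. In the same way $(2\varepsilon_2)(p)$ gives $\alpha_p' p^{-2s}$. The value at $y(p)$ depends only on $\pi_p$. Hence
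$$t_r = C_r (\alpha_p p^{-2s})^{a_1} (\alpha_p' p^{-2s})^{a_2}$$
with $C_r$ independent of $g$ and $s$. This defines $\Phi_p$. The computation is valid for every unitary unramified $\chi_p$, and $\Sigma_p$ does not change when $\chi_p$ is inverted. So $\Phi_p$ is symmetric.
\end{proof}

The $C_r$ are bounded by a fixed power of $p$, since $\pi_p$ is unitary. Expand $\Phi_p(X_1,X_2)$ in the basis $(X_1X_2)^n (X_1^m + X_1^{m-1}X_2 + \dots + X_2^m)$ of the symmetric polynomials. We obtain numbers $\beta(a,b)$ independent of $g$, with $\beta(1,1) = 1$, such that for every finite set $S \supseteq S_0$ and $\Re(s) \gg 0$
\begin{equation}\label{eq:Dirichlet}
\prod_{p \notin S} c_p(s) = \sum_{(ab,S) = 1} \beta(a,b) \lambda_g(a) \omega(b) (ab^2)^{-2s}.
\end{equation}
We set $\beta(a,b) = 0$ unless $ab$ is prime to $S_0$.

At the places $v \in S$ we use sections supported on the big cell. An element $u \in \overline{U}$ fixes $E'$ and is given by
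$$u e_i = e_i + x_i + \sum_j Y_{ij} e_j', \qquad u x = x - \sum_j (x,x_j) e_j' \quad (x \in V),$$
where $x_1, x_2 \in V$ and the matrix $Y = Y(u)$ satisfy $Y_{ij} + Y_{ji} = -(x_i,x_j)$. If $\det Y \neq 0$, then $u = u_1 m(u) w u_2$ with $u_1, u_2 \in U$ and $m(u) \in M$. Read in the cover, this equation defines a continuous function $m(u)$ with values in $\tilde{M}(\IQ_v)$. We claim that
\begin{equation}\label{eq:Bruhat}
A(m(u)) = Y^{-1}, \qquad m(u) x = x + \sum_{i,j} (x,x_j) (Y^{-1})_{ji}\, x_i \quad (x \in V).
\end{equation}
Indeed, $u e_i \equiv m(u) e_i'$ modulo $E^\perp$, which gives the first formula. For the second, choose $c_1, c_2$ such that $u(x + c_1e_1 + c_2e_2)$ lies in $E^\perp$. This vector is then congruent to $m(u)x$ modulo $E$, and the condition on the $c_i$ is $\sum_i c_i Y_{ij} = (x,x_j)$.

Comparing the two big cells in $P \bs H$ gives $\mathrm{d}u_2 = \lvert \det Y \rvert^{-2\rho} \mathrm{d}u$ for compatible Haar measures. Hence
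$$\calM_v(s) f(h) = \int_{\overline{U}} \lvert \det Y(u) \rvert^{s-\rho}\, \Sigma_v(m(u))^{-1} f(uh) \dd u.$$
Let $\varphi, \varphi' : \overline{U}(\IQ_v) \to \Sigma_v$ be smooth and compactly supported. Let $f_s$ and $f_s'$ be the sections supported on $\tilde P\overline{U}$ with these restrictions to $\overline{U}$. Their norms on $\Re(s) = 0$ are the $L^2$-norms of $\varphi$ and $\varphi'$, and $\langle \calM_v(s) f_s, f'_{\overline{s}} \rangle$ equals
\begin{equation}\label{eq:LocalIntegral}
J_v(s) := \int_{\overline{U}} \int_{\overline{U}} \lvert \det Y(u) \rvert^{s-\rho} \langle \Sigma_v(m(u))^{-1} \varphi(uu'), \varphi'(u') \rangle \dd u \dd u'.
\end{equation}

\begin{lem}\label{lem:Finite}
For every prime $p$ there are $\varphi, \varphi'$ such that $J_p(s)$ is a positive constant $J_p$ and
$$\frac{J_p}{\lVert \varphi \rVert \, \lVert \varphi' \rVert} \gg_p \begin{cases} 1 & \text{if } p \neq 3, \\ Q^{-\rho} & \text{if } p = 3. \end{cases}$$
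\end{lem}

\begin{proof}
Let $u_0 \in \overline{U}$ be given by $x_1 = x_2 = 0$ and $Y = \left(\begin{smallmatrix} 0 & 1 \\ -1 & 0 \end{smallmatrix}\right)$. Let $\Lambda \subseteq \Lambda_0$ be compact open subgroups of $\overline{U}(\IQ_p)$ such that $Y(u) \in \GL_2(\IZ_p)$ on $\Omega := u_0 \Lambda_0$. Suppose that $\frakv \in \Sigma_p$ is a unit vector with
\begin{equation}\label{eq:Fixed}
\Sigma_p\big(m(u)^{-1} m(uu')\big) \frakv = \frakv \qquad (u \in \Omega,\ u' \in \Lambda).
\end{equation}
Put $\varphi(u) = 1_\Omega(u) \Sigma_p(m(u)) \frakv$ and $\varphi' = 1_\Lambda \frakv$. Then \eqref{eq:LocalIntegral} equals $\vol(\Omega) \vol(\Lambda)$, and the quotient in the lemma is the square root of this number.

Let $p \neq 3$. As $\chi_p$ and $\eta_p$ are unramified, $\Sigma_p$ has a unit vector fixed by a neighbourhood of $1$ which is independent of $g$. By continuity \eqref{eq:Fixed} holds for a fixed small $\Lambda = \Lambda_0$.

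Let $p = 3$. Choose an open pro-$3$ subgroup $K_G \subseteq G(\IQ_3)$ whose lift fixes a unit vector of $\pi_3$. Let $K \subseteq \SL_2(\IZ_3)$ be the principal congruence subgroup of level $3$. The image of $K \times (1 + 3\IZ_3) \times K_G$ lifts to an open subgroup $K_M \subseteq \tilde{M}(\IQ_3)$. Consider the group $K'$ of all $A \in K$ with $A_{21} \equiv 0 \bmod Q$. It has the character $A \mapsto \eta_3(A_{22})$, which agrees with $\gamma_3\chi_3$ on the intersection with the Borel subgroup. So $\tau_3$ contains a unit vector on which $K'$ acts by this character. Moreover, $1 + 3\IZ_3 \subseteq D$ acts by $\eta_3$. We obtain a unit vector $\frakv \in \Sigma_3$ which is fixed by all $m \in K_M$ for which the second row of $A(m)$ is congruent to $(0,1)$ modulo $Q$.

Fix $\Lambda_0$ so small that $m(u)^{-1} m(uu') \in K_M$ for all $u \in \Omega$ and $u' \in \Lambda_0$, and that $\Lambda_0$ preserves the lattice $L_W$ spanned over $\IZ_3$ by $L$ and the $e_i, e_i'$. Put
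$$\Lambda := \{u' \in \Lambda_0 \mid u' e_2 \equiv e_2 \bmod Q L_W\}.$$
Since $Y_{ij}(u) = (ue_i,e_j)$, the matrices $Y(u)$ and $Y(uu')$ have the same second row modulo $Q$ for $u \in \Omega$ and $u' \in \Lambda$. By \eqref{eq:Bruhat} we have $A(m(u)^{-1}m(uu')) = Y(u) Y(uu')^{-1}$, and \eqref{eq:Fixed} follows. Finally, the vector
$$u'e_2 = e_2 + x_2 + Y_{21} e_1' - q(x_2) e_2'$$
takes at most $Q^{l+3}$ values modulo $Q$. So $\vol(\Lambda) \gg Q^{-2\rho}$.
\end{proof}

The weight of the modular form enters through the real place. For $\Psi \in C_c^\infty(\IR_{>0})$ write $\hat{\Psi}(s) = \int_0^\infty \Psi(t) t^{s-1} \dd t$.

\begin{lem}\label{lem:Real}
There are $\varphi$, $\varphi'$ and a real function $\Psi$, all independent of $g$, such that
$$\calW(X) := \frac{1}{2\pi i} \int_{\Re(s) = s_1} J_\infty(s) \hat{\Psi}(s)^2 X^{2s} \dd s$$
vanishes for $X < 1$, is $O(X^\nu)$ for $X \geq 1$, and satisfies $\lvert \calW(X) \rvert \gg X^\nu$ for large $X$.
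\end{lem}

\begin{proof}
For a sign $\epsilon$ and a real $2 \times 2$ matrix $Y$ put
$$B(Y) := Y_{11} + Y_{22} + \epsilon i (Y_{21} - Y_{12}), \qquad \text{so that} \qquad \lvert B(Y) \rvert^2 = \lVert Y \rVert^2 + 2 \det Y.$$
For one choice of $\epsilon$ the extreme weight vector $\frakv_\tau \in \tau_\infty$ of norm $1$ satisfies
\begin{equation}\label{eq:CoefficientTau}
\langle \tau_\infty(A) \frakv_\tau, \frakv_\tau \rangle^2 = \big( \overline{B(A)} / 2 \big)^{-2\kappa} \qquad (A \in \Mp_2(\IR)).
\end{equation}
Regard $\frakv = \frakv_\tau \otimes \frakv_\pi$ as a vector of $\Sigma_\infty$ supported on $\tilde{M}^1(\IR)$, and put
$$N(u) := \langle \Sigma_\infty(m(u))^{-1} \frakv, \frakv \rangle.$$
If $\det Y < 0$, then $m(u) \notin \tilde{M}^1(\IR)$ and $N(u) = 0$. If $\det Y > 0$, then $m(u)^{-1}$ has the components $Y / \sqrt{\det Y}$ in $\SL_2$ and $\sqrt{\det Y}$ in $D$. Let $Z$ be as in Lemma \ref{lem:Adelic} and let $\xi = \xi(u) \in \IC^2$ be the column with entries $(Z,x_1)$ and $(Z,x_2)$. By \eqref{eq:Bruhat},
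$$(m(u)^{-1} Z, \overline{Z}) = (Z,\overline{Z}) + \overline{\xi}^{\,t} Y^{-1} \xi.$$
Now \eqref{eq:CoefficientPi} and \eqref{eq:CoefficientTau} give, with a constant $C > 0$,
\begin{equation}\label{eq:KernelExact}
N(u)^2 = C (\det Y)^{3\kappa}\, \overline{B(Y)}^{\,-2\kappa} \Big( \overline{\xi}^{\,t} \adj(Y) \xi + (Z,\overline{Z}) \det Y \Big)^{-2\kappa}.
\end{equation}

Choose an isotropic plane in $V \otimes \IR$. The real vectors orthogonal to $Z$ form a negative definite space, so $x \mapsto (Z,x)$ maps this plane isomorphically onto $\IC$. Hence it has a basis $x_1, x_2$ with $\xi = (1, \epsilon i)^t$. For this $\xi$ we have $\overline{\xi}^{\,t} \adj(Y) \xi = B(Y)$. Let $u_\infty \in \overline{U}(\IR)$ be the element with these $x_1, x_2$ and $Y = 0$. As $u \to u_\infty$ with $\det Y > 0$, the last bracket in \eqref{eq:KernelExact} is $B(Y) + o(\lVert Y \rVert)$, while $\lvert B(Y) \rvert \asymp \lVert Y \rVert$. Thus
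$$N(u)^2 = C (\det Y)^{3\kappa} \lvert B(Y) \rvert^{-4\kappa} (1 + o(1)).$$
Since $x_1$ and $x_2$ are linearly independent, the four entries of $Y$ are part of a system of coordinates at $u_\infty$. So there are arbitrarily small neighbourhoods of $u_\infty$ whose part with $\det Y > 0$ is connected. On such a part $N$ is continuous. Hence, with a constant sign,
\begin{equation}\label{eq:KernelSize}
\pm \Re N(u) \asymp \lvert N(u) \rvert \asymp (\det Y)^{\frac{3\kappa}{2}} \lVert Y \rVert^{-2\kappa}.
\end{equation}

Take $\varphi = \varphi_0 \frakv$ and $\varphi' = \varphi_0' \frakv$, where $\varphi_0$ and $\varphi_0'$ are non-negative bump functions at $u_\infty$ and at $1$. Then $\varphi_1(u) := \int \varphi_0(uu') \varphi_0'(u') \dd u'$ is non-negative and positive at $u_\infty$. Take the supports so small that \eqref{eq:KernelSize} and $\lvert \det Y \rvert \leq \frac14$ hold on the support of $\varphi_1$. Let $\Psi \geq 0$ be non-zero and supported in $[\frac12,2]$, and let $\Psi_2$ be its multiplicative convolution with itself. Mellin inversion gives
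$$\calW(X) = \int_{\det Y > 0} \varphi_1(u) (\det Y)^{-\rho} N(u)\, \Psi_2\!\left( \frac{1}{X^2 \det Y} \right) \mathrm{d}u.$$
This vanishes for $X < 1$. Insert \eqref{eq:KernelSize} and substitute $Y = Y'/X$. For $X \geq 1$ we get
$$\lvert \calW(X) \rvert \ll X^{2\rho - \kappa - 4} \int_{\frac14 \leq \det Y' \leq 4} \lVert Y' \rVert^{-2\kappa} \dd Y'.$$
The integral converges because $\kappa > 1$, and $2\rho - \kappa - 4 = \nu$. For the lower bound take real parts. By \eqref{eq:KernelSize} the integrand then has constant sign, so we may restrict $Y'$ to a fixed small ball on which $\Psi_2(1/\det Y')$ is positive.
\end{proof}

\begin{thm}\label{thm:KeyEstimate}
Let $S \supseteq S_0$ be finite. For all $Q$ and $g$ as above and all $X > 0$ we have
$$T_g(X) := \sum_{(ab,S) = 1} \beta(a,b) \lambda_g(a) \omega(b)\, \calW\!\left( \frac{X}{ab^2} \right) \ll_S Q^\rho.$$
\end{thm}

\begin{proof}
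Take the spherical sections outside $S$ and the sections of Lemmas \ref{lem:Finite} and \ref{lem:Real} at the places in $S$. Multiply the first global section by $\hat{\Psi}(s) X^{2s}$ and the second by $\hat{\Psi}(s)$. Apply Lemma \ref{lem:CauchySchwarz}. Up to constants coming from the measures and from $\Psi$, its right side is $\prod_{v \in S} \lVert \varphi_v \rVert^2 \lVert \varphi_v' \rVert^2$, and by \eqref{eq:Dirichlet} the integral on its left side is $T_g(X) \prod_{p \in S} J_p$. Lemma \ref{lem:Finite} gives the claim.
\end{proof}

\section{Averaging Over Newforms}\label{sec:Averaging}

Let $\Xi$ be the set of even characters $\omega$ modulo $Q$ with $\omega(1 + Q/3) = e^{2\pi i/3}$. They are primitive, and they form a coset of the group of even characters modulo $Q/3$. So the mean of $\omega(d)$ over $\Xi$ vanishes unless $d \equiv \pm 1 \bmod Q/3$. For $\omega \in \Xi$ the newforms are an orthogonal basis of $S_k(\Gamma_0(Q),\omega)$. Define
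$$w_g := \frac{\Gamma(k-1)}{(4\pi)^{k-1} \langle g,g \rangle}, \qquad \IE[\,\cdot\,] := \frac{1}{\lvert \Xi \rvert} \sum_{\omega \in \Xi} \sum_g w_g [\,\cdot\,],$$
where the Petersson norm is taken over $\Gamma_0(Q) \bs \IH$. The Petersson formula \cite[Chapter 14]{IwaniecKowalski} states
$$\sum_g w_g \lambda_g(a) \overline{\lambda_g(a')} = \delta_{aa'} + 2\pi i^{-k} \sum_{\substack{c > 0 \\ Q \mid c}} \frac{S_\omega(a,a';c)}{c} J_{k-1}\!\left( \frac{4\pi\sqrt{aa'}}{c} \right),$$
where $S_\omega$ is the Kloosterman sum twisted by $\omega$ and $J_{k-1}$ is the Bessel function. Multiply by $\omega(b) \overline{\omega(b')}$ and average over $\Xi$. Then at most $6c/Q$ terms of each Kloosterman sum survive. Since $J_{k-1}(x) \ll x^{k-1}$, we obtain for $1 \leq b, b' < Q/6$ prime to $3$
\begin{equation}\label{eq:Orthogonality}
\IE\big[ \lambda_g(a) \omega(b) \overline{\lambda_g(a') \omega(b')} \big] = \delta_{aa'} \delta_{bb'} + O\big( Q^{-k} (aa')^{\frac{k-1}{2}} \big).
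\end{equation}
In particular $\IE[1] \ll 1$. We use Theorem \ref{thm:KeyEstimate} twice, first with $X \asymp Q$ to bound $\beta$.

\begin{lem}\label{lem:MeanSquare}
For $X \geq 1$ we have
$$\sum_{a,b} \Big\lvert \beta(a,b)\, \calW\!\left( \frac{X}{ab^2} \right) \Big\rvert^2 \ll X^{2\rho}.$$
If $\nu \geq 0$, then also $\sum_{ab^2 \leq X} \lvert \beta(a,b) \rvert^2 \ll X^{2\rho}$.
\end{lem}

\begin{proof}
Let $R$ be the first sum. It has at most $2X$ non-zero terms, all with $ab^2 \leq X$. Take $S = S_0$ and let $Q$ be the least power of $3$ above $C_1 X$, where $C_1$ is a large constant. By \eqref{eq:Orthogonality} and Cauchy--Schwarz,
$$\IE\big[ \lvert T_g(X) \rvert^2 \big] = R + O\big( (X/Q)^k R \big) \geq R/2.$$
By Theorem \ref{thm:KeyEstimate} the left side is $O(Q^{2\rho}) = O(X^{2\rho})$. For the second claim replace $X$ by a large constant multiple and use the lower bound for $\calW$.
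\end{proof}

In the second application $X$ will be close to $Q^2$, and then the error term in \eqref{eq:Orthogonality} is too large. It comes from points of a low horocycle which are close to rational numbers with small denominator. A fixed cusp form is exponentially small at such points, and we use one to weight the average. Let $\phi = \sum_{n \geq 1} a_\phi(n) e^{2\pi i n z}$ be the normalized newform of weight $2$ for $\Gamma_0(27)$. We have $a_\phi(1) = 1$ and $\sum_{n \leq X} a_\phi(n)^2 \ll X^2$. Put
$$L_g := \sum_{n \geq 1} a_\phi(n) \overline{\lambda_g(n)}\, n^{-\frac{k-1}{2}}.$$
Deligne's bound and $k \geq 8$ show that $L_g \ll 1$.

\begin{lem}\label{lem:Mollifier}
Let $1 < \theta < 2$, let $Q$ be large and put $X = Q^\theta$. For $ab^2 \leq X$ and $3 \nmid b$ we have
$$\IE\big[ L_g \lambda_g(a) \omega(b) \big] = \delta_{b1}\, a_\phi(a) a^{-\frac{k-1}{2}} + r(a,b), \qquad \text{where} \quad \sum_{a,b} \lvert r(a,b) \rvert^2 \ll_\theta X Q^{4-2k}.$$
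\end{lem}

\begin{proof}
Consider the Eisenstein series
$$E_\omega(z) := \frac12 \sum_{\substack{(c,d) = 1 \\ Q \mid c}} \overline{\omega}(d) (cz+d)^{2-k}.$$
Then $\phi E_\omega \in S_k(\Gamma_0(Q),\omega)$, and unfolding against $E_\omega$ gives $\phi E_\omega = \sum_g w_g L_g\, g$. So the average in the lemma is $a^{-\frac{k-1}{2}}$ times the $a$-th Fourier coefficient of
$$\frac{1}{\lvert \Xi \rvert} \sum_{\omega \in \Xi} \omega(b)\, \phi E_\omega = \delta_{b1} \phi + \phi R_b.$$
Here $R_b$ collects the terms with $c \neq 0$, and we have used $b < Q/6$. Only $d \equiv \pm b \bmod Q/3$ contributes. Hence
$$\lvert R_b(z) \rvert \leq \sum_{0 \neq \lambda \in \IZ z + \IZ} \Big\lvert \frac{Q}{3} \lambda + b \Big\rvert^{2-k}.$$
We claim that for $y = \Im(z)$ with $b^2/X \leq y \leq 1$
\begin{equation}\label{eq:Pointwise}
\lvert \phi(z) R_b(z) \rvert \ll_\theta y^{-1} (Q^2 y)^{\frac{2-k}{2}}.
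\end{equation}

Let $\mu$ be the length of a shortest non-zero vector of $\IZ z + \IZ$. Then $\sum_{\lambda \neq 0} \lvert \lambda \rvert^{2-k} \ll \mu^{2-k}$. The number $t = y/\mu^2$ is the largest imaginary part in the $\SL_2(\IZ)$-orbit of $z$. As $\phi$ is a cusp form, $y \lvert \phi(z) \rvert \ll e^{-c_0 t}$ for some $c_0 > 0$. If $\mu \geq 6b/Q$, then $\lvert \frac Q3 \lambda + b \rvert \geq \frac Q6 \lvert \lambda \rvert$ for all $\lambda \neq 0$. In this case
$$R_b(z) \ll (Q\mu)^{2-k} = (Q^2 y)^{\frac{2-k}{2}}\, t^{\frac{k-2}{2}},$$
and \eqref{eq:Pointwise} follows. If $\mu < 6b/Q$, then $t > Q^2/(36X) = Q^{2-\theta}/36$. So $\phi(z)$ is smaller than every power of $Q^{-1}$. On the other hand $R_b(z) \ll \mu^{2-k} \leq y^{2-k} \leq Q^{2k}$, since every $cz+d$ is a non-zero vector of $\IZ z + \IZ$. This proves \eqref{eq:Pointwise} in the second case.

Let $1 \leq A \leq X/b^2$. Parseval's identity on the line $y = 1/A$ and \eqref{eq:Pointwise} give
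$$\sum_{A/2 < a \leq A} \lvert r(a,b) \rvert^2 \ll A^{1-k} \cdot A^2 (A/Q^2)^{k-2} = A Q^{4-2k}.$$
It remains to sum over $A = 2^{-n} X/b^2$ and over $b$.
\end{proof}

\section{The Weight Bound}

\begin{thm}\label{thm:Cusp}
Let $l \geq 10$. A non-zero cusp form of half-integral weight $\kappa$ on $\IH_l$ satisfies $\kappa \geq \frac{3l-7}{4}$.
\end{thm}

\begin{proof}
The claim is that $\nu \leq \rho/2$, so we may assume $\nu > 0$. We first choose $S$. By Lemma \ref{lem:MeanSquare} and Cauchy--Schwarz,
$$\sum_{a \leq A} \lvert \beta(a,1) a_\phi(a) \rvert \ll A^{\rho+1}.$$
We have $\nu + \frac{k-1}{2} = l - 2$, and this exceeds $\rho + 1$ because $l \geq 10$. Hence the series
$$\sum_{a \geq 1} \lvert \beta(a,1) a_\phi(a) \rvert\, a^{-\nu - \frac{k-1}{2}}$$
converges. Its part with $a > 1$ and $(a,S) = 1$ becomes as small as we like if $S$ contains sufficiently many primes. The function $\calW$ does not depend on $S$. By Lemma \ref{lem:Real} we can therefore fix $S$ such that for large $X$
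\begin{equation}\label{eq:MainTerm}
\bigg\lvert \sum_{(a,S) = 1} \beta(a,1) a_\phi(a) a^{-\frac{k-1}{2}}\, \calW\!\left( \frac Xa \right) \bigg\rvert \geq \frac12 \lvert \calW(X) \rvert \gg X^\nu.
\end{equation}

Let $X = Q^\theta$ with $1 < \theta < 2$. Theorem \ref{thm:KeyEstimate} gives $\IE[L_g T_g(X)] \ll Q^\rho$. By Lemma \ref{lem:Mollifier} this average is the sum in \eqref{eq:MainTerm} plus
$$\sum_{(ab,S) = 1} \beta(a,b)\, \calW\!\left( \frac{X}{ab^2} \right) r(a,b) \ll X^{\rho + \frac12} Q^{2-k},$$
where we have used Cauchy--Schwarz and Lemma \ref{lem:MeanSquare}. Thus
$$X^\nu \ll Q^\rho + X^{\rho+\frac12} Q^{2-k}.$$
Now $2\nu - (2\rho + 3 - k) = l - 9 > 0$. So for $\theta$ close to $2$ the last term is $o(X^\nu)$. Letting $Q \to \infty$ gives $\theta \nu \leq \rho$, and $\theta \to 2$ finishes the proof.
\end{proof}

\begin{thm}\label{thm:All}
Let $l \geq 3$. A non-zero modular form of half-integral weight $\kappa$ on $\IH_l$ satisfies $\kappa \geq \frac{3l-14}{4}$.
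\end{thm}

\begin{proof}
For $l \leq 10$ the bound is at most the singular weight. For $l \geq 11$, Lemma \ref{lem:Derivative} and Theorem \ref{thm:Cusp} give $\kappa + 1 \geq \frac{3(l-1)-7}{4}$.
\end{proof}

\begin{cor}\label{cor:Square}
Let $F \neq 0$ be a modular form of odd weight less than $\frac{3l-14}{2}$. Then the divisor of $F$ on $\IH_l$ has a component of odd multiplicity.
\end{cor}

\begin{proof}
Otherwise $F$ has a holomorphic square root on the simply connected domain $\IH_l$. This square root is a modular form of half-integral weight, contradicting Theorem \ref{thm:All}.
\end{proof}

\begin{rem}\label{rem:Existence}
Let $l \geq 5$. A standard argument shows that every half-integral weight $\kappa > l$ occurs. As in Lemma \ref{lem:Adelic}, small congruence subgroups $\Gamma$ lift to $\tilde{G}(\IR)$, so they carry a line bundle of weight $\kappa$. The canonical bundle has weight $l$, and the bundle of weight $\kappa - l$ has constant positive curvature. The holomorphic section $(Z,\overline{Z_0})^{-\kappa}$ is square integrable on $\IH_l$. Cut it off outside a large ball around $Z_0$ and choose $\Gamma$ neat and so small that the ball embeds in $\Gamma \bs \IH_l$. The $\overline{\partial}$ of the resulting section has small $L^2$-norm, so H\"ormander's theorem gives a non-zero holomorphic section close to it.

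We expect that the first half-integral weight is $l - O(1)$. Our argument does not prove this, since a family of about $Q^2$ newforms cannot separate more than about $Q^2$ coefficients.
\end{rem}

\begin{exmpl}
For $l = 19$, the case of polarized K3 surfaces, the singular weight is $\frac{17}{2}$. No arithmetic group has a non-zero modular form of weight $\frac{17}{2}$, $\frac{19}{2}$ or $\frac{21}{2}$, or a non-zero cusp form of weight $\frac{23}{2}$. For $l = 26$ the Borcherds form $\Phi_{12}$ has the singular weight $12$, whereas every half-integral weight is at least $\frac{33}{2}$.
\end{exmpl}

\end{document}
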